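\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools,hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Ccal}{\mathcal{C}}
\newcommand{\Dcal}{\mathcal{D}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Fcal}{\mathcal{F}}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\Mcal}{\mathcal{M}}
\newcommand{\Pcal}{\mathcal{P}}
\newcommand{\Rcal}{\mathcal{R}}
\newcommand{\Scal}{\mathcal{S}}
\newcommand{\Xcal}{\mathcal{X}}
\newcommand{\Zcal}{\mathcal{Z}}
\newcommand{\Ubar}{\bar U}
\newcommand{\ubar}{\bar u}
\newcommand{\vbar}{\bar v}
\newcommand{\e}{\varepsilon}
\newcommand{\TV}{\operatorname{TV}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\step}[1]{\vskip0.2cm\noindent{\it Step #1:} }

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

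\title[Inviscid limits to large BV solutions]{Inviscid limits of isothermal Navier-Stokes flows and stability of entropy solutions with arbitrarily large total variation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the vanishing viscosity limit for the one-dimensional isothermal Navier-Stokes system with constant viscosity.
For initial data away from vacuum and of arbitrarily large total variation, we prove that the Navier-Stokes flows converge, on every time interval and without extraction of a subsequence, to the entropy solution of the isothermal Euler system constructed by Nishida.
The rate is algebraic when the data are constant near the far fields.
We also prove that these large BV solutions are H\"older stable in the class of inviscid limits, under any initial perturbation of finite relative entropy.
The proof uses neither viscous shock profiles nor Poincar\'e type inequalities.
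We minimize a weighted relative entropy over all wave patterns and over the shape of the weight inside each shock layer. The Euler-Lagrange equation then controls the entropy production pointwise, whatever the amplitude of the shock.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the one-dimensional Navier-Stokes system for an isothermal gas with a constant viscosity coefficient \(\nu>0\). Written in Lagrangian mass coordinates, it reads
\begin{equation}\label{NS}
\left\{\begin{aligned}
&v^\nu_t-u^\nu_x=0,\\
&u^\nu_t+p(v^\nu)_x=\nu\Big(\frac{u^\nu_x}{v^\nu}\Big)_x,
\end{aligned}\right.
\qquad p(v)=\frac1v,
\end{equation}
where \(v^\nu\) is the specific volume and \(u^\nu\) is the velocity. Setting \(\nu=0\) gives the isothermal Euler system
\begin{equation}\label{Euler}
\left\{\begin{aligned}
&v_t-u_x=0,\\
&u_t+p(v)_x=0.
\end{aligned}\right.
\end{equation}

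The system \eqref{Euler} is one of the few physical systems of conservation laws that are well-posed in the large. The theory of Glimm \cite{Glimm} requires small total variation, but Nishida \cite{Nishida} constructed global entropy solutions of \eqref{Euler} for all BV data away from vacuum. Colombo-Risebro \cite{CR} proved that such solutions form an \(L^1\)-Lipschitz semigroup. Cheng \cite{Cheng} showed that they are unique among bounded entropy solutions with the strong trace property, and Chen-Faile-Krupa \cite{CFK} obtained H\"older stability in the same class. We refer to \cite{Krupa,Talamini} for recent results on the role and the validity of trace properties. It is natural to ask whether Nishida's solutions are the ones selected by the physical viscosity.

For small BV data, Bianchini-Bressan \cite{BB} justified the limit of artificial viscosity, and Bressan-Yang \cite{BY} found a rate. For the physical viscosity, matched asymptotic expansions apply to piecewise smooth flows (see \cite{HL,LWW}, and \cite{GX,Yu} for general parabolic systems). Compensated compactness gives subsequences converging to some entropy solution, without identifying it: see Chen-Perepelitsa \cite{CP} for isentropic gases, \cite{SS} for asymptotically isothermal gases, and \cite{HW} for \eqref{Euler} with an artificial viscosity.

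A different approach is the method of \(a\)-contraction with shifts \cite{KV16,KV21}. With it, Kang-Vasseur \cite{KVInv} proved that weak Riemann shocks of the isentropic Euler system are stable among inviscid limits. Chen-Kang-Vasseur \cite{CKV} extended this to all small BV solutions, for viscosities that grow with the density; see also \cite{MV} for an outflow problem and \cite{CCVW} for weak planar shocks. For the isothermal gas, Eo-Eun-Kang-Oh \cite{EEKO} proved the stability of a single weak shock among inviscid limits. These results rest on a nonlinear Poincar\'e type inequality, which is reached through an expansion in the shock amplitude, and the contraction around a viscous profile can fail for large shocks \cite{BC}.

In this paper we justify the inviscid limit from \eqref{NS} to Nishida's solutions, with no restriction on the total variation, on the amplitude or number of shocks, or on time. As far as we know, the inviscid limit of a Navier-Stokes system had not been identified for general BV data of arbitrary size.

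\subsection{Inviscid limits and stability of large BV solutions}
We fix any two end states \(U_\pm=(v_\pm,u_\pm)\in\RR^+\times\RR\). For \(M>0\), let
\[
\Dcal_M\coloneqq\big\{\Ubar=(\vbar,\ubar)\colon\RR\to\RR^+\times\RR \ \big|\ \Ubar-U_\pm\in L^1(\RR^\pm),\ \TV(\log\vbar)+\TV(\ubar)\le M\big\}.
\]
The following is the only deep result on \eqref{Euler} that we use (see also \cite[Section 1]{CFK}).

\begin{proposition}[Nishida \cite{Nishida}, Colombo-Risebro \cite{CR}]\label{prop:CR}
There is a semigroup \((S_t)_{t\ge0}\) on \(\bigcup_M\Dcal_M\) whose trajectories are entropy solutions of \eqref{Euler}, with the following properties. For each \(M\) there exist \(M'\) and \(L\) such that \(S_t\Dcal_M\subset\Dcal_{M'}\) for all \(t\ge0\), and
\begin{equation}\label{Lip}
\|S_t\Ubar-S_{t'}\Ubar'\|_{L^1(\RR)}\le L\big(\|\Ubar-\Ubar'\|_{L^1(\RR)}+|t-t'|\big),\qquad \Ubar,\Ubar'\in\Dcal_M.
\end{equation}
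If \(\Ubar\) is piecewise constant and \(t\) is small, then \(S_t\Ubar\) is obtained by piecing together the Lax solutions of the Riemann problems at the jumps of \(\Ubar\).
\end{proposition}

Let \((\underline v,\underline u)\) be smooth monotone functions equal to \(U_\pm\) for \(\pm x\ge1\). We call an initial datum \((v^0,u^0)\) of \eqref{NS} \emph{regular} if \(v^0-\underline v\in H^2(\RR)\), \(u^0-\underline u\in H^1(\RR)\) and \(\inf v^0>0\). It generates a unique global solution (see \cite{Hoff} and \cite[Theorem 1.1]{EEKO}), which belongs for each \(T>0\) to
\begin{multline*}
\Xcal_T\coloneqq\{(v,u)\mid v-\underline v,\,u-\underline u\in L^\infty(0,T;H^1(\RR)),\ u-\underline u\in L^2(0,T;H^2(\RR)),\\
v,\,v^{-1}\in L^\infty((0,T)\times\RR)\}.
\end{multline*}
As in \cite{EEKO,KVInv}, we work with the effective velocity associated with the Bresch-Desjardins entropy \cite{BD}, and with the relative entropy of Dafermos \cite{Dafermos} and DiPerna \cite{DiPerna}:
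\[
h^\nu\coloneqq u^\nu-\nu\frac{v^\nu_x}{v^\nu},\qquad U^\nu\coloneqq(v^\nu,h^\nu),\qquad
\eta\big((v,h)|(\vbar,\ubar)\big)\coloneqq\Phi\Big(\frac v{\vbar}\Big)+\frac{(h-\ubar)^2}2,
\]
where \(\Phi(z)=z-1-\log z\). Our main result is as follows.

\begin{theorem}\label{thm:inviscid}
Let \(M>0\) be any constant. There exists \(C>0\), depending only on \(M\) and \(U_\pm\), such that the following holds.\\
Let \(\Ubar^0\in\Dcal_M\) and \(\Ubar(t)=(\vbar,\ubar)(t)\coloneqq S_t\Ubar^0\). Let \(\{(v^\nu,u^\nu)\}_{\nu>0}\) be solutions of \eqref{NS} with regular initial data such that
\[
\Ecal_0\coloneqq\limsup_{\nu\to0}\Ecal_0^\nu<\infty,\qquad\text{where}\quad\Ecal_0^\nu\coloneqq\int_\RR\eta\big(U^\nu(0)|\Ubar^0\big)dx.
\]
Let \(T>0\), and let \(I\) be a bounded open interval.\\
(i) (Stability) We have
\begin{equation}\label{stab}
\limsup_{\nu\to0}\sup_{0\le t\le T}\int_\RR\eta\big(U^\nu(t)|\Ubar(t)\big)dx\le C\big(\Ecal_0+\sqrt{T\Ecal_0}\big).
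\end{equation}
Every sequence \(\nu\to0\) has a subsequence along which \((v^\nu,u^\nu)\) converges weakly as Radon measures on \((0,\infty)\times\RR\). Each such limit \(U_\infty\) satisfies, for \(0\le t_1<t_2\),
\begin{equation}\label{stab-limit}
\frac{|U_\infty-\Ubar|\big((t_1,t_2)\times I\big)}{t_2-t_1}\le C\Big(\Ecal_0+\sqrt{(t_2+|I|)\Ecal_0}\Big).
\end{equation}
(ii) (Convergence) If \(\Ecal_0=0\), then the whole family converges: as \(\nu\to0\),
\begin{equation}\label{conv}
\|v^\nu-\vbar\|_{L^\infty(0,T;L^1(I))}+\|u^\nu-\ubar\|_{L^2(0,T;L^1(I))}\to0.
\end{equation}
(iii) (Rate) If \(\Ubar^0=U_\pm\) near \(\pm\infty\) and \(\Ecal_0^\nu=O(\nu^{1/36})\), then the left-hand side of \eqref{conv} is \(O(\nu^{1/72})\).
\end{theorem}

\begin{remark}
(1) Mollifying \(\Ubar^0\) at the scale \(\sqrt\nu\) gives regular data with \(\Ecal_0^\nu\le C\sqrt\nu\). Hence every trajectory of the semigroup is an inviscid limit of Navier-Stokes flows.\\
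(2) The perturbations need not be small, nor uniformly bounded, nor uniformly away from vacuum, and no trace property is assumed. The estimates contain no shift. The square root in \eqref{stab} accounts for the displacement of shocks, as in the inviscid estimate of \cite{CFK}.\\
(3) We treat constant viscosity only, whereas \cite{EEKO} also allows the coefficients \(v^{-\alpha}\), \(0<\alpha\le1\). We do not claim a uniform BV bound for \(U^\nu\) itself, and the exponent \(1/72\) has not been optimized.
\end{remark}

Theorem \ref{thm:inviscid} follows from an estimate at fixed viscosity. It says that a Navier-Stokes flow stays close in relative entropy to a BV function, which in turn stays close in \(L^1\) to the entropy solution.

\begin{theorem}\label{thm:main}
Let \(M>0\) be any constant. There exist \(C,\nu_0>0\), depending only on \(M\) and \(U_\pm\), such that the following holds.\\
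Let \(R,T>0\) and \(\nu<\nu_0\). Let \(\Ubar^0\in\Dcal_M\) satisfy \(\Ubar^0=U_\pm\) for \(\pm x>R\). Let \((v^\nu,u^\nu)\) be a solution of \eqref{NS} with a regular initial datum such that
\begin{equation}\label{E-def}
E\coloneqq\int_\RR\eta\big(U^\nu(0)|\Ubar^0\big)dx+(1+R+T)\nu^{1/36}\le\nu^{-1/72}.
\end{equation}
Then there exists \(\psi\in\Dcal_C\) such that
\begin{equation}\label{main-est}
\int_\RR\eta\big(U^\nu(T)|\psi\big)dx\le CE,\qquad\|\psi-S_T\Ubar^0\|_{L^1(\RR)}\le C\big(E+\sqrt{TE}\big).
\end{equation}
Moreover, for every bounded interval \(I\),
\begin{equation}\label{u-h}
\int_0^T\|u^\nu-h^\nu\|_{L^1(I)}^2\,dt\le C\nu(|I|+E)E.
\end{equation}
\end{theorem}

\subsection{Main ideas of the proof}
We take from Chen-Krupa-Vasseur \cite{CKrV} the strategy of measuring a weighted relative entropy with respect to step functions whose fronts are allowed to be misplaced. Weights of this kind for large isothermal data appear, without viscosity, in \cite{Cheng,CFK}. The use of the \(L^1\) theory to remove the shifts goes back to \cite{CFK}. Three ingredients are different here.

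First, across a shock our weight \(a\) changes by the same factor as the specific volume, but its shape inside the layer is not prescribed. It is found by minimization, with a cost of the type \(\nu\int|a_x|\log|a_x|\). The cost is designed so that the Euler-Lagrange equation reduces the entropy production of the layer to the elementary inequality \(X(1-\log X)\le1\) (Proposition \ref{prop:layer}). It also makes wide layers unfavorable, which allows us to put many layers side by side.

Second, we do not run a front tracking algorithm. At each time we minimize over a finite set of wave patterns, which is closed under interactions thanks to a discrete version of Nishida's functional. If two approaching fronts of a minimizer were close, their interaction would lower the minimum. So no interaction has to be resolved at the viscous level.

Third, we add the \(L^1\) distance to the entropy solution as a penalty, in the spirit of the doubling of variables for Hamilton-Jacobi equations \cite{CL}. This replaces the differential equations for the shifts.

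\section{Proof of Theorem \ref{thm:main}: Uniform Estimate}\label{sec:main}

In this section and the next, \(C\) and \(c\) denote positive constants depending only on \(M\) and \(U_\pm\), and \(\nu_0\) is taken small in terms of them. We drop the superscript \(\nu\), write \(p=1/v\), and denote positive and negative parts by \((\cdot)^\pm\).

\subsection{Preliminaries}
\subsubsection{Transformation of the system}
The system \eqref{NS} gives
\begin{equation}\label{vh}
v_t=u_x,\qquad h_t=-p_x,\qquad u=h-\nu\frac{p_x}p.
\end{equation}
Since \(u_t\in L^2(0,T;L^2)\) and \(v_t\in L^2(0,T;H^1)\), both \(u-\underline u\) and \(v-\underline v\) lie in \(C([0,T];H^1)\). Hence \(v-\underline v\) and \(h-\underline u\) lie in \(C^1([0,T];L^2)\). Moreover, \(h\) solves the ODE \(\nu h_t=p(u-h)\), whose coefficients and initial datum are continuous. Thus \(h\) is continuous, and \(p(t,\cdot)\in C^1(\RR)\).

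\subsubsection{Estimates on the relative entropy}
Let \(\Ubar,\Ubar'\) range over a fixed compact subset of \(\RR^+\times\RR\). Then \(\eta(U|\Ubar)\) is comparable to \(|U-\Ubar|^2\) when \(U=(v,h)\) is in a compact neighborhood of this set, and to \(1+h^2+v+|\log v|\) otherwise. Therefore, for all \(U\in\RR^+\times\RR\),
\begin{align}
\eta(U|\Ubar')&\le C\eta(U|\Ubar)+C|\Ubar-\Ubar'|,\label{eta1}\\
|U-\Ubar|&\le C\sqrt{\eta(U|\Ubar)}+C\eta(U|\Ubar),\label{eta2}\\
h^2+v+|\log v|&\le C+C\eta(U|\Ubar).\label{eta3}
\end{align}

\subsubsection{Choice of parameters}
We choose \(\delta\in[\nu^{1/36},2\nu^{1/36}]\) such that \(\log(v_+/v_-)\in\delta\ZZ\), and we set
\[
\ell\coloneqq\delta^{12},\qquad\e\coloneqq\delta^4\sqrt\nu,\qquad\kappa\coloneqq\min\big\{1,\sqrt{E/T}\big\}.
\]
By \eqref{E-def}, for small \(\nu_0\),
\begin{equation}\label{param}
\nu\le\delta^{36},\qquad\log\frac1\nu\le\frac1\delta,\qquad(1+R+T)\frac\delta2\le E\le\sqrt{\frac2\delta},\qquad\kappa^2\ge\frac\delta2.
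\end{equation}

\subsection{Wave patterns on a lattice}
The Riemann invariants of \eqref{Euler} are
\[
r_1=\tfrac12(u+\log v),\qquad r_2=\tfrac12(u-\log v).
\]
Define \(G(k)=0\) for \(k\le0\), and \(G(\sinh\tau+\tau)=\sinh\tau-\tau\) for \(\tau\ge0\). Then \(G'=\tanh^2(\tau/2)\). So \(G\) is convex, \(0\le G'<1\), and \(G(k)\le Ck^3\) for \(k\ge0\). We write \([\,\cdot\,]\) for the right value minus the left value. By the Rankine-Hugoniot condition, two states are joined by an \(i\)-wave of \eqref{Euler} if and only if
\begin{equation}\label{curves}
[r_i]=-k,\qquad[r_{3-i}]=-G(k)
\end{equation}
for some \(k\in\RR\) (see \cite{Nishida}). The wave is a rarefaction if \(k<0\). If \(k>0\) it is a shock, whose speed is \((-1)^i\) times the geometric mean of the two pressures. We set
\[
K\coloneqq2(M+1),\qquad\vartheta\coloneqq G'(K)<1,\qquad\beta\coloneqq\frac{1-\vartheta}5.
\]

An \emph{\(i\)-front} is a pair \((k,g)\in(\delta\ZZ)^2\), standing for the jump \([r_i]=-k\), \([r_{3-i}]=-g\). Its \emph{defect} is \(\omega\coloneqq G(k)-g\), and its \emph{strength} is \(s\coloneqq|k-g|=|[\log v]|\). We allow only two kinds of fronts:
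\begin{itemize}
\item \emph{rarefactions}, for which \((k,g)=(-\delta,0)\);
\item \emph{shocks}, for which \(k>0\) and \(-(1-\beta)\delta<\omega<\delta\).
\end{itemize}
In particular \(g\ge0\). The pair \((\delta,0)\) is a shock, which we call a \emph{unit shock}. The \emph{potential} of a finite sequence of fronts is
\[
Q\coloneqq\sum_{\text{shocks}}\big(k-\beta G(k)+\phi(\omega)\big),\qquad\phi(\omega)\coloneqq\frac\beta2\omega^++(1+3\beta)\omega^-.
\]
Note that \(\phi\) is subadditive, and that a unit shock contributes at most \(\delta\) to \(Q\).

By the choice of \(\delta\), there is \(e_0\in[\delta,3\delta)\) such that the Riemann invariants of \(U_+-(0,e_0)\) differ from those of \(U_-\) by elements of \(\delta\ZZ\). A \emph{pattern} \(\Pcal\) is a finite sequence of fronts with \(Q\le M+1\) which joins states
\[
V_0=U_-,\quad V_1,\quad\dots,\quad V_N=U_+-(0,e_0).
\]
The \(j\)-th front lies between \(V_{j-1}\) and \(V_j=(v_j,u_j)\). We put \(p_j=1/v_j\), and define its speed by
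\[
\sigma_j\coloneqq(-1)^i\sqrt{p_{j-1}p_j}\quad\text{for an \(i\)-shock},\qquad\sigma_j\coloneqq\frac{p_j-p_{j-1}}\delta\quad\text{for a rarefaction}.
\]
For an \(i\)-rarefaction, \((-1)^ip_{j-1}<\sigma_j<(-1)^ip_j\).

\begin{lemma}\label{lem:pattern}
There are finitely many patterns, and their states lie in a compact set depending only on \(M\) and \(U_\pm\). Each pattern satisfies \(\sum_js_j\le C\) and \(N\le N_*\coloneqq C/\delta\). Its shocks satisfy
\begin{equation}\label{defect}
\sum_{\text{shocks}}k\le K,\qquad ck\le s=k-g\le k,\qquad|\omega|\le C\delta^{2/3}s.
\end{equation}
\end{lemma}
\begin{proof}
The first bound in \eqref{defect} holds since \(Q\ge\frac12\sum_{\text{shocks}}k\). If \(g=0\), then \(0\le\omega=G(k)\le\min\{\delta,Ck^3\}\). If \(g\ge\delta\), then \(G(k)>\beta\delta\), so \(|\omega|<\delta\le Ck^3\). In both cases \(|\omega|\le C\delta^{2/3}k\), and so \(k-g\ge(1-\vartheta)k-|\omega|\ge ck\). Finally, summing the jumps of \(u=r_1+r_2\) shows that \(\delta\) times the number of rarefactions equals \(u_N-u_0+\sum_{\text{shocks}}(k+g)\le C\). The other claims follow.
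\end{proof}

Two adjacent fronts are \emph{approaching} in the following two cases, and in each case we define their \emph{interaction}.

(a) A 2-front is followed by a 1-front. We exchange the two fronts.

(b) They are \(i\)-fronts \((k',g')\), \((k'',g'')\) of the same family, and at least one is a shock. Let \(k\coloneqq k'+k''\in[0,K]\) and \(\tilde\omega\coloneqq G(k)-g'-g''\). Let \(\varrho\in\delta\ZZ\) be the number of least modulus such that
\[
\omega\coloneqq\tilde\omega-\varrho\in\big(-(1-\beta)\delta,\delta\big).
\]
We replace the two fronts by the \(i\)-shock \((k,g'+g''+\varrho)\), whose defect is \(\omega\), and by \(|\varrho|/\delta\) \emph{reflected} fronts of the other family. These are rarefactions if \(\varrho>0\) and unit shocks if \(\varrho<0\). The new 1-fronts are placed before the new 2-fronts. If \(k=0\), then \(\omega\in\delta\ZZ\) must vanish, so the \(i\)-shock is \((0,0)\) and we omit it.

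In both cases the total jump is unchanged.

\begin{lemma}\label{lem:Q}
In case (b), the potential decreases by at least \(\beta|\varrho|/2\). In particular, every interaction turns a pattern into a pattern.
\end{lemma}
\begin{proof}
Let \(D\coloneqq G(k)-G(k')-G(k'')\), so that \(\tilde\omega=\omega'+\omega''+D\). By subadditivity of \(\phi\), the change of \(Q\) is at most \(Q_1+Q_2\), where
\[
Q_1\coloneqq k-(k')^+-(k'')^+-\beta D+\phi(D),\qquad Q_2\coloneqq\phi(\omega)-\phi(\tilde\omega)+\varrho^-.
\]
For two shocks, \(D\ge0\) by convexity, and \(Q_1=-\beta D/2\le0\). For a shock and a rarefaction, \(-\vartheta\delta\le D\le0\), and \(Q_1\le-\delta+(1+4\beta)(1-5\beta)\delta\le0\).

If \(\varrho=0\), then \(Q_2=0\). If \(\varrho>0\), then \(\omega\ge0\) by minimality, and \(Q_2=-\beta\varrho/2\). If \(\varrho<0\), then \(\omega\le\beta\delta\) and \(\tilde\omega<0\), and therefore
\[
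Q_2=\phi(\omega)+(1+3\beta)\omega-3\beta|\varrho|=\big(1+\tfrac72\beta\big)\omega^+-3\beta|\varrho|\le2\beta\delta-3\beta|\varrho|\le-\beta|\varrho|.\qedhere
\]
\end{proof}

\subsection{Construction of the weight}
We say that a point or a state is \emph{ahead} of a 2-front if it lies on its right, and ahead of a 1-front if it lies on its left. To the state \(V_j\) of a pattern we attach
\[
a_j\coloneqq\exp\Big(\frac{2Q}\beta+\sum\big\{s_l:\text{the \(l\)-th front is a shock and \(V_j\) is ahead of it}\big\}\Big),\qquad b_j\coloneqq a_jp_j.
\]
Then \(1\le a_j\le C\). Since \(\log p=r_2-r_1\), if the \(j\)-th front belongs to the family \(i\), then
\begin{equation}\label{ab}
\begin{aligned}
a_j&=e^{(-1)^is_j}a_{j-1},&b_j&=b_{j-1}&&\text{for a shock},\\
a_j&=a_{j-1},&b_j&=e^{(-1)^is_j}b_{j-1}&&\text{for a rarefaction}.
\end{aligned}
\end{equation}
Let \(N_\times\le N_*^2\) be the number of pairs, adjacent or not, in which a 2-front precedes a 1-front. We define the \emph{rank}
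\[
\Rcal(\Pcal)\coloneqq N_\times+(N_*^2+1)\Big(N+\frac{2Q}{\beta\delta}\Big),\qquad0\le\Rcal(\Pcal)\le C\delta^{-3}.
\]

\begin{lemma}\label{lem:rank}
An interaction of the fronts \(j\) and \(j+1\) lowers the rank by at least \(1\), and it does not increase the weight of any state \(V_l\) with \(l\ne j\).
\end{lemma}
\begin{proof}
In case (a), \(N_\times\) drops by \(1\), while \(N\), \(Q\) and these weights are unchanged. In case (b), \(2Q/\beta\) drops by at least \(|\varrho|\). The number \(N\) grows by at most \(|\varrho|/\delta-1\), which gives the first claim. The total strength of the shocks of each family grows by at most \(|\varrho|\). A state \(V_l\), \(l\neq j\), is ahead of the interacting and outgoing fronts of one family only. This gives the second claim.
\end{proof}

\subsection{Distance to the entropy solution}
Given a pattern \(\Pcal\) and positions \(y=(y_1,\dots,y_N)\) with \(y_1\le\dots\le y_N\), let \(V_y\) be the function equal to \(V_j\) on \((y_j,y_{j+1})\), where \(y_0=-\infty\) and \(y_{N+1}=\infty\). We set \(|y|_\infty=\max_{1\le j\le N}|y_j|\) (zero if \(N=0\)) and
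\[
\psi_y\coloneqq V_y+(0,e_0\one_{\{x>0\}})\in\Dcal_C,\qquad
\Psi^0_\Pcal(t,y)\coloneqq\|S_{T-t}\psi_y-S_T\Ubar^0\|_{L^1(\RR)}+\delta|y|_\infty.
\]

\begin{lemma}\label{lem:Psi}
There is a smooth function \(\Psi_\Pcal\ge0\) on \(\{t\le T,\ y_1\le\dots\le y_N\}\) such that
\begin{equation}\label{Psi}
|\Psi_\Pcal-\Psi_\Pcal^0|\le\nu,\qquad|\partial_{y_j}\Psi_\Pcal|\le Cs_j,\qquad\Big|\partial_t\Psi_\Pcal+\sum_j\sigma_j\partial_{y_j}\Psi_\Pcal\Big|\le C\delta^{2/3}.
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{Lip}, \eqref{defect} and \(s_j\ge\delta\), the function \(\Psi^0_\Pcal\) is Lipschitz, with constant \(Cs_j\) in \(y_j\). Suppose that the \(y_j\) are distinct and nonzero, and let \(\sigma=(\sigma_1,\dots,\sigma_N)\). For small \(\tau>0\), \eqref{Lip} gives
\[
|\Psi^0_\Pcal(t+\tau,y+\tau\sigma)-\Psi^0_\Pcal(t,y)|\le C\|\psi_{y+\tau\sigma}-S_\tau\psi_y\|_{L^1}+C\delta\tau.
\]
As in the usual error estimate for front tracking \cite{Bressan}, we bound the last norm jump by jump. The jump at \(x=0\) contributes \(C\delta\tau\), and each rarefaction contributes \(C\delta^2\tau\). For an \(i\)-shock \((k,g)\), let \(k^\sharp\) and \(k^\flat\) be the sizes of the \(i\)-wave and of the other wave in the Lax solution. By \eqref{curves},
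\[
k^\sharp+G(k^\flat)=k,\qquad k^\flat+G(k^\sharp)=g.
\]
Thus \(k^\sharp,k^\flat\le K\), \(|k-k^\sharp|\le\vartheta|k^\flat|\) and \(|k^\flat|\le|\omega|+\vartheta|k-k^\sharp|\). It follows that \(|k-k^\sharp|+|k^\flat|\le C|\omega|\). So the \(i\)-wave is a shock whose states and speed differ from those of the front by at most \(C|\omega|\), and the contribution is at most \(C|\omega|\tau\). By Lemma \ref{lem:pattern}, the sum of all contributions is at most \(C\delta^{2/3}\tau\).

Hence \(\Psi^0_\Pcal\) satisfies the last two bounds in \eqref{Psi} almost everywhere. We obtain \(\Psi_\Pcal\) by averaging \(\Psi^0_\Pcal(t+t',y+y')\) against a smooth probability density supported in \(\{t'<0,\ y_1'<\dots<y_N'\}\), sufficiently near the origin.
\end{proof}

To correct the right end state in the relative entropy, we use
\begin{equation}\label{zeta}
\zeta(x)\coloneqq\int_{-\infty}^x\Big(\delta^7\one_{(-\delta^{-3},\delta^{-3})}+(e_0-2\delta^4)\one_{(0,1)}\Big),\qquad\hat U=(v,\hat h)\coloneqq(v,h-\zeta).
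\end{equation}
The function \(\zeta\) increases from \(0\) to \(e_0\), and \(\|\zeta-e_0\one_{\{x>0\}}\|_{L^1}\le C\delta\). The sign \(\zeta'\ge0\) is favorable when the pressure is large, as for the pseudo-shocks in \cite{CKV}. We now define
\begin{equation}\label{S-def}
\Scal(t,\Pcal,y)\coloneqq\sum_{j=0}^Na_j\int_{y_j}^{y_{j+1}}\eta\big(\hat U(t)|V_j\big)dx+\kappa\Psi_\Pcal(t,y)+\delta^4\Rcal(\Pcal).
\end{equation}
All three terms are nonnegative.

\subsection{Layers and their cost}
An \emph{arrangement} consists of a pattern \(\Pcal\), intervals \(I_j=[x_j^-,x_j^+]\) with \(x_j^-\le x_j^+\le x_{j+1}^-\), and nondecreasing functions \(\chi_j\) equal to \(0\) on the left of \(I_j\) and to \(1\) on its right. We call \(I_j\) the \emph{layer} of the \(j\)-th front. A pair \((\Pcal,y)\) is the arrangement with \(I_j=\{y_j\}\). We put \(\chi_0=1\), \(\chi_{N+1}=0\), and
\[
F(x,U)\coloneqq\sum_{j=0}^N(\chi_j-\chi_{j+1})(x)\,a_j\,\eta(U|V_j).
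\]
This is a convex combination of the functions \(a_j\eta(U|V_j)\), and it has the form
\begin{equation}\label{F-form}
F(x,U)=a(x)\Big(\frac{h^2}2-\log v\Big)+b(x)v-d_1(x)h+d_2(x),
\end{equation}
with coefficients bounded by \(C\). Here \(a\), \(b\) and \(d_1\) are the corresponding combinations of \(a_j\), \(b_j\) and \(a_ju_j\). Let \(d\chi(y)=d\chi_1(y_1)\cdots d\chi_N(y_N)\), a probability measure on \(I_1\times\dots\times I_N\). Since \(F\) is affine in \((\chi_1,\dots,\chi_N)\) and \(\chi_j(x)=\int\one_{\{x>y_j\}}d\chi\) for a.e. \(x\),
\begin{equation}\label{cake}
\int\Scal(t,\Pcal,y)\,d\chi=\int_\RR F(x,\hat U(t))\,dx+\kappa\int\Psi_\Pcal(t,y)\,d\chi+\delta^4\Rcal(\Pcal).
\end{equation}

Fix a smooth nondecreasing function \(\chi_*\) equal to \(0\) on \((-\infty,0]\) and to \(1\) on \([1,\infty)\). A \emph{configuration} \(\Ccal\) is an arrangement in which every \(\chi_j\) is absolutely continuous, and every rarefaction has \(|I_j|=\ell\) and \(\chi_j(x)=\chi_*((x-x_j^-)/\ell)\). The length and the shape of the shock layers are free. We now define their cost.

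For a shock of strength \(s\), let \(m_\pm\coloneqq e^{\pm s/2}\), and let \(\lambda\coloneqq\frac s2\coth\frac s2-1\ge0\) be the mean value of \(\log m\) on \([m_-,m_+]\). For \(m\in[m_-,m_+]\) and \(J\ge0\), define
\begin{gather}
\gamma(m)\coloneqq\log m+\frac12\Big(\frac1{m^2}-1\Big),\qquad A(m)\coloneqq\int_{m_-}^m\big(\gamma(\mu)-\lambda\big)d\mu,\notag\\
\Zcal(m,J)\coloneqq\min\big\{J-\e-A(m),\ \max\{m,1\}(J-\e)\big\},\label{Z-def}\\
\Lambda(m,J)\coloneqq-\Zcal(m,0)+J\int_1^J\frac{\Zcal(m,\xi)-\Zcal(m,0)}{\xi^2}\,d\xi.\notag
\end{gather}
We have \(\e\le-\Zcal(m,0)\le C\) and \(1\le\partial_J\Zcal\le m_+\). Hence \(\Lambda\) is continuous up to \(J=0\), and
\begin{equation}\label{Legendre}
J\partial_J\Lambda-\Lambda=\Zcal.
\end{equation}
In particular \(\Lambda\) is convex in \(J\). Also, \(\Lambda\ge-C\), and \(\Lambda\ge J\log J\) for \(J\ge1\).

If the \(j\)-th front is a shock, then by \eqref{ab} we can write \(a=\alpha_jm\) on \(I_j\), where \(\alpha_j\coloneqq\sqrt{a_{j-1}a_j}\) and \(m\) goes monotonically from \(m_-\) behind the shock to \(m_+\) ahead of it. With \(\Lambda\) corresponding to \(s=s_j\), we set
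\[
\Lcal_j\coloneqq\alpha_j\int_{I_j}\Lambda\Big(m,\nu\frac{|m_x|}m\Big)dx.
\]

\begin{lemma}\label{lem:cost}
Every shock layer of a configuration satisfies \(\Lcal_j\ge c\e|I_j|-Cs_j\nu/\delta\). If \(|I_j|\ge\nu^2\) and \(\log a\) is affine on \(I_j\), then \(\Lcal_j\le C|I_j|+Cs_j\nu/\delta\).
\end{lemma}
\begin{proof}
Let \(J=\nu|m_x|/m\), so that \(\int_{I_j}J\,dx=\nu s_j\). We have
\[
\e-m_+J(\log J)^-\le\Lambda\le C+m_+J(\log J)^+.
\]
For \(0<\xi\le1\) we have \(J(\log J)^-\le J\log(1/\xi)+\xi\). Taking \(\xi=\e/(2m_+)\) gives \(\Lambda\ge\e/2-CJ\log(1/\nu)\). In the affine case, \(J=\nu s_j/|I_j|\le C/\nu\). Both claims now follow from \eqref{param}.
\end{proof}

Our functional and its minimum are
\[
\Fcal(t,\Ccal)\coloneqq\int\Scal(t,\Pcal,y)\,d\chi+\sum_{\text{shocks}}\Lcal_j,\qquad\Mcal(t)\coloneqq\inf_\Ccal\Fcal(t,\Ccal),
\]
where the infimum runs over all configurations of all patterns. By Lemma \ref{lem:cost},
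\begin{equation}\label{lower}
0\le\int\Scal(t,\Pcal,y)\,d\chi\le\Fcal(t,\Ccal)+C\nu/\delta.
\end{equation}

\subsection{Advancing the fronts}
We say that an arrangement is obtained from another one by \emph{advancing} if it consists of the same fronts, possibly in a different order, and if \(\tilde\chi_j\le\chi_j\) for each 2-front and \(\tilde\chi_j\ge\chi_j\) for each 1-front. Here the fronts keep their old labels, and tildes denote the new objects. The next lemma shows that advancing is cheap, even where the entropy concentrates.

\begin{lemma}\label{lem:advance}
In this situation, let \(\Omega\) be the set where \(\tilde\chi_j\neq\chi_j\) for some \(j\). Then
\[
\int_\RR\tilde F(x,\hat U)\,dx\le\int_\RR F(x,\hat U)\,dx+C|\Omega|+C\Big(|\Omega|\int_\RR F(x,\hat U)\,dx\Big)^{1/2}.
\]
\end{lemma}
\begin{proof}
For a.e. \(x\), at most one of the numbers \(\chi_j(x)\) differs from \(0\) and \(1\). The weight \(a_0\), and the jumps of \(r_1\), \(r_2\) and \(\log a\) across each front, do not depend on the order of the fronts. Therefore the numbers \(\chi_j(x)\) determine \(F(x,\cdot)\), and \(\tilde F=F\) a.e. outside \(\Omega\). Moreover, by \eqref{ab},
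\[
a=a_0\prod_{\text{shocks}}\big(1+(e^{\pm s_j}-1)\chi_j\big),\qquad b=b_0\prod_{\text{rarefactions}}\big(1+(e^{\pm s_j}-1)\chi_j\big),
\]
with the sign \(+\) for 2-fronts and \(-\) for 1-fronts. Thus \(\tilde a\le a\) and \(\tilde b\le b\). From \eqref{F-form}, \(\log v\le\sqrt v\) and \eqref{eta3}, we get
\[
\tilde F-F\le C\big((\log v)^++|\hat h|+1\big)\le C(1+\sqrt F).
\]
We integrate this over \(\Omega\).
\end{proof}

\begin{lemma}\label{lem:inflate}
If \(\Scal(t,\Pcal,y)\le2/\delta\), then
\begin{equation}\label{inflate1}
\Mcal(t)\le\Scal(t,\Pcal,y)+C\delta^{9/2}.
\end{equation}
If in addition the fronts \(j\) and \(j+1\) are approaching and \(y_{j+1}-y_j\le3\ell\), then
\begin{equation}\label{inflate2}
\Mcal(t)\le\Scal(t,\Pcal,y)-\delta^4/2.
\end{equation}
\end{lemma}
\begin{proof}
We prove \eqref{inflate1} under the weaker bound \(\Scal\le3/\delta\). Assign to each 2-front a cell \([2n\ell,(2n+1)\ell]\), and to each 1-front a cell \([(2n-1)\ell,2n\ell]\), with \(n\in\ZZ\). We can take the cells distinct, each lying ahead of the position \(y_j\) of its front and within distance \((2N+2)\ell\) of it. We use the cells as layers, with \(\log a\) affine on the shock layers. This gives a configuration obtained from \((\Pcal,y)\) by advancing, with \(|\Omega|\le CN^2\ell\le C\delta^{10}\).

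A 1-front that preceded a 2-front still does, so the rank does not increase. By Lemma \ref{lem:advance}, the first term in \eqref{cake} grows by at most \(C\delta^{9/2}\). Moving the fronts anywhere into their cells changes \(\psi_y\) in \(L^1\), and \(|y|_\infty\), by at most \(CN\ell\). So the second term grows by at most \(CN\ell+2\nu\). The cost of the layers is at most \(CN\ell+C\nu/\delta\) by Lemma \ref{lem:cost}. This proves \eqref{inflate1}.

For \eqref{inflate2}, we first move the front \(j\) to \(y_{j+1}\) if it is a 2-front, and otherwise we move the 1-front \(j+1\) to \(y_j\). By Lemma \ref{lem:advance} and \eqref{Psi}, \(\Scal\) grows by at most \(C\delta^{11/2}\). We then let the two fronts interact, and we place all outgoing fronts at their common position. This does not change \(\psi_y\) and does not increase \(|y|_\infty\). By Lemma \ref{lem:rank}, \(\Scal\) drops by at least \(\delta^4-2\nu\). We conclude by applying \eqref{inflate1} to the new pattern.
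\end{proof}

\subsection{Main proposition}

\begin{proposition}\label{prop:main}
The infimum \(\Mcal(t)\) is attained for every \(t\in[0,T]\), and \(\Mcal\) is continuous. Suppose that \(t<T\) and \(\Mcal(t)\le1/\delta\). Let \(a\) be the weight of a minimizer at time \(t\), and let \(w\coloneqq a\,p(t,\cdot)\). Then
\begin{equation}\label{Dini}
\limsup_{\tau\to0+}\frac{\Mcal(t+\tau)-\Mcal(t)}\tau\le-\frac\nu2\int_\RR\frac{w_x^2}w\,dx+C(\kappa^2+\delta).
\end{equation}
\end{proposition}

\subsection{Proof of Theorem \ref{thm:main} from Proposition \ref{prop:main}}
\step{1} We first estimate \(\Mcal(0)\). For \(i=1,2\), the function
\[
\rho_i\coloneqq r_i(\Ubar^0)-r_i(U_-)-\tfrac12e_0\one_{\{x>0\}}
\]
takes constant values in \(\delta\ZZ\) for \(\pm x>R\), and \(\TV(\rho_1)+\TV(\rho_2)\le M+1\). By the coarea formula, the mean of \(\TV(\delta\lfloor\rho_i/\delta+\xi\rfloor)\) over \(\xi\in(0,1)\) is \(\TV(\rho_i)\). So there is a step function with values in \(\delta\ZZ\) and total variation at most \(\TV(\rho_i)\), which is within \(\delta\) of \(\rho_i\) and equals \(\rho_i\) for \(|x|>R\).

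We split the jumps of these two step functions into rarefactions and unit shocks. The resulting sequence has \(Q\le M+1\), so it is a pattern \(\Pcal\). Its positions satisfy \(|y|_\infty\le R\) and \(\|\psi_y-\Ubar^0\|_{L^1}\le CR\delta\). By \eqref{eta1}, \eqref{Lip}, \eqref{zeta} and \eqref{param}, \(\Scal(0,\Pcal,y)\le CE\le1/\delta\). Hence \(\Mcal(0)\le CE\) by \eqref{inflate1}.

\step{2} Since \(\Mcal\) is continuous, \eqref{Dini} implies
\[
\Mcal(t)\le\Mcal(0)+CT(\kappa^2+\delta)\le CE
\]
as long as \(\Mcal\le1/\delta\). By \eqref{param}, \(CE<1/\delta\), so this bound holds on all of \([0,T]\). By \eqref{lower}, there exist \(\Pcal\) and \(y\) with \(\Scal(T,\Pcal,y)\le CE\). We take \(\psi=\psi_y\). The first term in \eqref{S-def}, together with \eqref{eta1}, gives the first bound in \eqref{main-est}. The second term gives
\[
\|\psi-S_T\Ubar^0\|_{L^1}\le CE/\kappa+\nu\le C(E+\sqrt{TE}).
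\]

\step{3} Let \(a\) and \(w\) be as in Proposition \ref{prop:main}. By \eqref{vh},
\[
|u-h|\le\nu\frac{|w_x|}w+\nu\frac{|a_x|}a,\qquad\int_\RR\frac{|a_x|}a\,dx\le\sum_js_j\le C_1.
\]
By \eqref{eta3}, \eqref{cake} and \eqref{lower}, \(\int_Iw^{-1}dx\le C\int_Iv\,dx\le C(|I|+E)\). Hence the Cauchy-Schwarz inequality gives
\[
D(t)\coloneqq\big((\|u-h\|_{L^1(I)}-C_1\nu)^+\big)^2\le C\nu(|I|+E)\cdot\nu\int_\RR\frac{w_x^2}w\,dx.
\]
The function \(D\) is continuous. We insert this bound in \eqref{Dini} and integrate. Since \(\Mcal(T)\ge-C\nu/\delta\), we get \(\int_0^TD\,dt\le C\nu(|I|+E)E\). As \(\nu T\le CE^2\) by \eqref{param}, this proves \eqref{u-h}. \qed

\section{Proof of Proposition \ref{prop:main}}

\subsection{An inequality for shock layers of any amplitude}
We begin with the estimate that takes the place of the nonlinear Poincar\'e type inequality of \cite{KV21}. It uses the following properties of \(A\).

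\begin{lemma}\label{lem:A}
For every \(s>0\), we have \(A(m_\pm)=0\), \(A\ge0\) on \([m_-,1]\), and \(A(m)\ge-\lambda(m-1)\) on \([1,m_+]\).
\end{lemma}
\begin{proof}
Since \(m_-m_+=1\), the mean value of \(m^{-2}\) on \([m_-,m_+]\) is \(1\). So the mean value of \(\gamma\) is \(\lambda\), and \(A(m_\pm)=0\). A direct integration gives
\[
A(1)=\cosh\frac s2-1-\frac s2\tanh\frac s4=\Big(\sinh\frac s2-\frac s2\Big)\tanh\frac s4\ge0.
\]
As \(\gamma'(m)=(m^2-1)/m^3\), the function \(A\) is concave on \([m_-,1]\), and \(\gamma\ge\gamma(1)=0\). The two inequalities follow.
\end{proof}

\begin{proposition}\label{prop:layer}
Let \(s>0\) be any constant, and let \(I=[x^-,x^+]\). Let \(m\) be absolutely continuous and nondecreasing on \(I\) with \(m(x^\pm)=m_\pm\). Let \(p\in C^1(I)\) and \(\tilde\sigma\in C(I)\) be positive, and let \(H\in C(I)\). Put
\begin{equation}\label{f-def}
J\coloneqq\nu\frac{m_x}m,\qquad W\coloneqq mp,\qquad f\coloneqq\frac{H^2-1}2+\log\frac p{\tilde\sigma}+\lambda.
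\end{equation}
Assume that
\begin{equation}\label{EL}
\int_I\big(\varphi fm_x+\varphi_x\Zcal(m,J)\big)dx\le0\qquad\text{for all }\varphi\in C^1(I)\text{ with }\varphi(x^-)\ge0.
\end{equation}
Then
\begin{equation}\label{layer}
\int_I\Big(m_xpH-\nu W_x\frac{p_x}p\Big)dx\le\int_I\tilde\sigma m_x\,dx-\frac\nu2\int_I\frac{W_x^2}W\,dx+\frac{\e^2}{2\nu}\int_IW\,dx.
\end{equation}
\end{proposition}
\begin{proof}
\step{1} By \eqref{EL}, the function \(Z\coloneqq\Zcal(m,J)\in L^1(I)\) has an absolutely continuous representative, and
\[
Z_x=fm_x,\qquad Z(x^+)=0,\qquad Z(x^-)\ge0.
\]
Inverting \eqref{Z-def}, we find
\begin{equation}\label{law}
J=\e+\max\Big\{Z+A(m),\ \frac Z{\max\{m,1\}}\Big\}.
\end{equation}
Thus \(J\) is absolutely continuous as well, with \(J(x^+)=\e\) and \(J(x^-)\ge\e\).

\step{2} Almost everywhere on the set where the first entry in \eqref{law} attains the maximum, we have \(J_x=(f+\gamma(m)-\lambda)m_x\). On the complement, which is relatively open, Lemma \ref{lem:A} shows that \(m>1\) and
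\[
\frac{m-1}mZ<-A(m)\le\lambda(m-1).
\]
So \(Z/m<\lambda\) there, and \(mJ_x=(f-Z/m)m_x\ge(f-\lambda)m_x\). Let \(\mu=m\) on the first set and \(\mu=1\) on the second. Since \(\gamma(1)=0\), in both cases
\[
WJ_x\ge\mu p\big(f+\gamma(\mu)-\lambda\big)m_x.
\]
By the definitions of \(f\) and \(\gamma\), we have the identity
\[
pH-\mu p\big(f+\gamma(\mu)-\lambda\big)=-\frac{\mu p}2\Big(H-\frac1\mu\Big)^2+\mu p\Big(1-\log\frac{\mu p}{\tilde\sigma}\Big).
\]
The right-hand side is at most \(\tilde\sigma\), because \(X(1-\log X)\le1\) for \(X>0\). Therefore
\begin{equation}\label{pointwise}
m_xpH-WJ_x\le\tilde\sigma m_x\qquad\text{a.e. on }I.
\end{equation}

\step{3} Since \(p_x/p=W_x/W-m_x/m\), we have \(-\nu W_xp_x/p=-\nu W_x^2/W+JW_x\). By the boundary values found in Step 1,
\[
\int_IJW_x\,dx=\int_I(J-\e)W_x\,dx+\e\int_IW_x\,dx\le-\int_IWJ_x\,dx+\e\int_IW_x\,dx.
\]
Now \eqref{layer} follows from \eqref{pointwise} and \(\e W_x\le\frac\nu2W_x^2/W+\frac{\e^2}{2\nu}W\).
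\end{proof}

\begin{remark}
For a viscous 2-shock with speed \(\sigma\), the functions \(m=\sigma v\) and \(H=1/m\) satisfy \(J_x=(f+\gamma(m)-\lambda)m_x\) with \(\tilde\sigma=\sigma\), and they give equality in \eqref{pointwise}. This is the origin of the first entry in \eqref{law}. The second entry makes \(\Lambda(m,0)\) positive, so that wide layers are penalized.
\end{remark}

\subsection{Existence and structure of minimizers}

\begin{lemma}\label{lem:exist}
The infimum \(\Mcal(t)\) is attained for every \(t\in[0,T]\), and \(\Mcal\) is continuous.
\end{lemma}
\begin{proof}
In this proof, bounds may depend on \(\nu\) and on the solution. Testing with one fixed configuration shows that \(\Mcal\) is bounded above on \([0,T]\). If \(\Fcal(t,\Ccal)\le\sup\Mcal+1\), then Lemma \ref{lem:cost} bounds the costs \(\Lcal_j\) and the lengths \(|I_j|\). Since \(\Scal\ge\kappa(\delta|y|_\infty-\nu)\), all layers then lie in a bounded interval independent of \(t\).

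Along a minimizing sequence, we may assume that the pattern is fixed and that the endpoints \(x_j^\pm\) converge. Since \(\Lambda\) is superlinear in \(J\), the derivatives \(\chi_j'\) are equi-integrable. So, along a subsequence, \(\chi_j\) converges uniformly and \(\chi_j'\) converges weakly in \(L^1\). The limit is a configuration, and \eqref{cake} passes to the limit. The costs are lower semicontinuous, because \(\Lambda\) is continuous, bounded below and convex in \(J\); here we apply Tonelli's theorem on compact subintervals of the interior of each limit layer. Hence the infimum is attained.

Finally, \(t\mapsto U(t)-(\underline v,\underline u)\) is continuous in \(L^2\), and \(v\), \(v^{-1}\) are bounded. So the functions \(t\mapsto\Fcal(t,\Ccal)\) are equicontinuous when the layers lie in a fixed bounded interval. Thus \(\Mcal\) is continuous.
\end{proof}

\begin{lemma}\label{lem:structure}
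Let \(\Mcal(t)\le1/\delta\), and let \(\Ccal\) be a minimizer at time \(t\). Then:
\begin{enumerate}
\item every layer has length at most \(\ell\);
\item the layers of two approaching fronts are at distance more than \(\ell\);
\item all layers lie in \((-\delta^{-3},\delta^{-3})\), and \(\int_\RR F(x,\hat U)dx\le2/\delta\).
\end{enumerate}
\end{lemma}
\begin{proof}
Let \(B\) be the set of indices with \(|I_j|>\ell\); these fronts are shocks. By Fubini's theorem, we can choose \(y_j\in I_j\) for \(j\in B\) such that collapsing these layers to the points \(y_j\) gives an arrangement \(\Ccal^\sharp\) with
\begin{equation}\label{collapse}
\int\Scal\,d\chi^\sharp\le\int\Scal\,d\chi\le\Mcal(t)+C\nu/\delta\le2/\delta.
\end{equation}
Here we used \eqref{lower}. Hence there is a point \(y^\sharp\) in the product of the layers of \(\Ccal^\sharp\) with \(\Scal(t,\Pcal,y^\sharp)\le\Mcal(t)+C\nu/\delta\). Since \(C\nu/\delta<\delta^4/2\), it follows from \eqref{inflate2} that \(y^\sharp_{j+1}-y^\sharp_j>3\ell\) for every approaching pair. All layers of \(\Ccal^\sharp\) have length at most \(\ell\), so \(\Ccal^\sharp\) has the property (2).

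Suppose that \(B\) is not empty. A shock and the next front ahead of it are always approaching. Therefore, for each \(j\in B\), there is room to replace the point \(y_j\) by a layer of length \(\nu^2\) immediately ahead of it, on which \(\log a\) is affine. This gives a configuration \(\tilde\Ccal\), obtained from \(\Ccal^\sharp\) by advancing, with \(|\Omega|\le C\nu^2/\delta\). By Lemma \ref{lem:advance}, \eqref{Psi} and \eqref{collapse},
\[
\int\Scal\,d\tilde\chi\le\int\Scal\,d\chi+C\nu/\delta.
\]
Only the costs with \(j\in B\) have changed. So Lemma \ref{lem:cost} and \eqref{param} give
\[
\Fcal(t,\tilde\Ccal)-\Fcal(t,\Ccal)\le C\frac\nu\delta-c\e\ell\le\sqrt\nu\,\delta^{16}(C\delta-c)<0,
\]
which is a contradiction. Thus \(\Ccal^\sharp=\Ccal\), and (1) and (2) hold.

Finally, \(\kappa(\delta|y^\sharp|_\infty-\nu)\le2/\delta\) gives \(|y^\sharp|_\infty\le C\delta^{-5/2}\). Together with (1), \eqref{cake} and \eqref{collapse}, this proves (3).
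\end{proof}

\subsection{Relative entropy method}
Let \(q(\hat U;V_j)\coloneqq(p-p_j)(\hat h-u_j)\) be the flux of the relative entropy, and put
\[
[a\eta]_j\coloneqq a_j\eta(\hat U|V_j)-a_{j-1}\eta(\hat U|V_{j-1}),\qquad[aq]_j\coloneqq a_jq(\hat U;V_j)-a_{j-1}q(\hat U;V_{j-1}).
\]
Note that \(F(x,\hat U)=a_0\eta(\hat U|V_0)+\sum_{j=1}^N\chi_j[a\eta]_j\).

\begin{lemma}\label{lem:rel}
For a fixed configuration, with \(w=ap\),
\begin{equation}\label{rel}
\frac d{dt}\int_\RR F(x,\hat U)\,dx=\sum_{j=1}^N\int_{I_j}\chi_j'[aq]_j\,dx-\nu\int_\RR(w-b)_x\frac{p_x}p\,dx+\int_\RR(b-w)\zeta'\,dx.
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{F-form} and \eqref{vh}, the left-hand side equals
\[
\int_\RR\big((b-w)u_x-(a\hat h-d_1)p_x\big)dx.
\]
We write \(u_x=\zeta'+(\hat h-\nu p_x/p)_x\) and integrate by parts, using that \(b-w\to0\) at infinity and that \(u\) is bounded. This gives the last two terms of \eqref{rel}, plus the improper integral
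\[
\int_\RR\big(a_xp\hat h-b_x\hat h+d_1p_x\big)dx=\int_\RR\big(a_xp\hat h-b_x\hat h-(d_1)_xp\big)dx+a_Nu_Np_N-a_0u_0p_0.
\]
Since \(a_jq(\hat U;V_j)=a_jp\hat h-b_j\hat h-a_ju_jp+a_ju_jp_j\), this is the first term of \eqref{rel}.
\end{proof}

From now on, \(t<T\) satisfies \(\Mcal(t)\le1/\delta\), \(\Ccal\) is a minimizer at time \(t\), and \(\Psi=\Psi_\Pcal\).

\subsubsection{Control of shock layers}

\begin{lemma}\label{lem:shock}
If the \(j\)-th front is a shock, then
\begin{multline*}
\int_{I_j}\Big(\chi_j'[aq]_j-\nu(w-b)_x\frac{p_x}p\Big)dx\\
\le\kappa\sigma_j\int\partial_{y_j}\Psi\,d\chi-\frac\nu2\int_{I_j}\frac{w_x^2}w\,dx+\int_{I_j}w\zeta'\,dx+Cs_j(\kappa^2+\delta).
\end{multline*}
\end{lemma}
\begin{proof}
By the reflection \(x\to-x\), \(u\to-u\), it suffices to treat a 2-shock. We write \(\sigma\), \(s\), \(\alpha\) for \(\sigma_j\), \(s_j\), \(\alpha_j\), and set
\[
\Delta\coloneqq m_+-m_-=2\sinh\frac s2,\qquad z\coloneqq\frac{u_{j-1}-u_j}\Delta,\qquad H\coloneqq\hat h-\frac{m_+u_j-m_-u_{j-1}}\Delta.
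\]
We have \(z=(k+g)/(2\sinh\frac{k-g}2)\), which equals \(1\) when \(g=G(k)\). So \eqref{defect} gives \(|z-1|\le C|\omega|/s\le C\delta^{2/3}\).

\step{1} We compute the jumps. Since \(\sigma v_{j-1}=m_-\) and \(\sigma v_j=m_+\),
\begin{align*}
m_+\eta(\hat U|V_j)&=\frac{m_+}2(\hat h-u_j)^2+\sigma v+m_+\log\frac p\sigma+m_+\log m_+-m_+,\\
m_+q(\hat U;V_j)&=(m_+p-\sigma)(\hat h-u_j),
\end{align*}
and the same holds with \((m_-,V_{j-1})\) in place of \((m_+,V_j)\). We subtract, using \(m_-m_+=1\) and the definition of \(\lambda\). The result is
\begin{equation}\label{jumps}
[a\eta]_j=\alpha\Delta\Big(\frac{H^2-z^2}2+\log\frac p\sigma+\lambda\Big),\qquad[aq]_j=\alpha\Delta(pH-\sigma z).
\end{equation}

\step{2} We verify \eqref{EL}. Let \(\Psi_j(y_j)\) be the integral of \(\Psi(t,y)\) with respect to \(\prod_{l\ne j}d\chi_l(y_l)\), and put
\[
\theta(x)\coloneqq\frac{\kappa\Psi_j'(x)}{\alpha\Delta},\qquad\tilde\sigma\coloneqq\sigma\exp\Big(\theta+\frac{z^2-1}2\Big).
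\]
By \eqref{Psi}, \(|\theta|\le C\kappa\). With \(f\) as in \eqref{f-def}, we have \([a\eta]_j-\kappa\Psi_j'=\alpha\Delta f\).

Let \(\varphi\in C^1(I_j)\) with \(\varphi(x_j^-)\ge0\). We push the layer \(I_j\) and the measure \(d\chi_j\) forward by the map \(x\mapsto x+\tau\varphi(x)\). By Lemma \ref{lem:structure}(2), there is free space on the right of \(I_j\), so this gives a configuration for small \(\tau\ge0\). Since \(\chi_j'=m_x/\Delta\), the derivative of \eqref{cake} at \(\tau=0\) is
\[
\int_{I_j}\varphi\big(\kappa\Psi_j'-[a\eta]_j\big)\chi_j'\,dx=-\alpha\int_{I_j}\varphi fm_x\,dx.
\]
After a change of variables, the cost of the new layer is
\[
\alpha\int_{I_j}\Lambda\Big(m,\frac J{1+\tau\varphi_x}\Big)(1+\tau\varphi_x)\,dx.
\]
By \eqref{Legendre} and dominated convergence, as \(|\Zcal|\le C(1+J)\), its derivative at \(\tau=0\) is \(-\alpha\int_{I_j}\varphi_x\Zcal(m,J)dx\). The sum of the two derivatives is nonnegative by minimality, which is \eqref{EL}.

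\step{3} On \(I_j\) we have \(b_x=0\) and \(w=\alpha W\). By \eqref{jumps} and Proposition \ref{prop:layer}, the left-hand side in the lemma is at most
\[
\alpha\int_{I_j}(\tilde\sigma-\sigma z)m_x\,dx-\frac\nu2\int_{I_j}\frac{w_x^2}w\,dx+\frac{\e^2}{2\nu}\int_{I_j}w\,dx.
\]
By \eqref{zeta} and Lemma \ref{lem:structure}(3), \(\e^2/\nu=\delta^8\le\zeta'\) on \(I_j\). By Taylor expansion,
\[
\tilde\sigma-\sigma z\le\sigma\theta+C\big(\theta^2+(z-1)^2\big)\le\sigma\theta+C(\kappa^2+\delta).
\]
Since \(\alpha\int_{I_j}\theta m_x\,dx=\kappa\int\partial_{y_j}\Psi\,d\chi\) and \(\alpha\Delta\le Cs\), the lemma follows.
\end{proof}

\subsubsection{Control of rarefaction layers}

\begin{lemma}\label{lem:rare}
We have
\[
\sum_{\text{rarefactions}}\int_{I_j}\Big(\chi_j'\big([aq]_j-\sigma_j[a\eta]_j\big)-\nu(w-b)_x\frac{p_x}p+\nu\frac{w_x^2}w\Big)dx\le C\delta.
\]
\end{lemma}
\begin{proof}
For a rarefaction, \(a_j=a_{j-1}\), \(u_j-u_{j-1}=\delta\), \(p_j-p_{j-1}=\sigma_j\delta\) and \(\sigma_j\log(p_j/p_{j-1})=|\sigma_j|\delta\). The terms containing \(\hat h\) cancel, and we find
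\[
[aq]_j-\sigma_j[a\eta]_j=a_j\delta\Big(\frac{p_{j-1}+p_j}2+|\sigma_j|-p-\sigma_j^2v\Big)\le a_j\delta\Big(\frac{p_{j-1}+p_j}2-|\sigma_j|\Big)\le C\delta^2,
\]
because \(p+\sigma_j^2v\ge2|\sigma_j|\). There are at most \(C/\delta\) rarefactions, so these terms contribute at most \(C\delta\).

On \(I_j\) the weight \(a\) is constant, so \(w_xp_x/p=w_x^2/w\). What remains is
\[
\nu\int_{I_j}b_x(\log p)_x\,dx=\nu\int_{I_j}b_{xx}\log v\,dx\le\frac{C\nu\delta}{\ell^2}\int_{I_j}\big(1+F(x,\hat U)\big)dx,
\]
where we used \eqref{eta3}. By Lemma \ref{lem:structure}(3), the sum over \(j\) is at most \(C\nu/\ell^2\le C\delta\).
\end{proof}

\subsection{Proof of Proposition \ref{prop:main}}
In view of Lemma \ref{lem:exist}, it remains to prove \eqref{Dini}. Let \(\Ccal_\tau\) be obtained from \(\Ccal\) by translating each rarefaction layer by \(\sigma_j\tau\) and leaving the shock layers where they are.

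By Lemma \ref{lem:structure}(2), two layers of \(\Ccal\) can touch only if their fronts are not approaching. Then either a 1-front is followed by a 2-front, or they are rarefactions of the same family, for which \(\sigma_j<\sigma_{j+1}\). In neither case do the layers move toward each other. So \(\Ccal_\tau\) is a configuration for small \(\tau\ge0\), and
\[
\Mcal(t+\tau)-\Mcal(t)\le\Fcal(t+\tau,\Ccal_\tau)-\Fcal(t,\Ccal).
\]
The costs and the rank do not depend on \(\tau\). By \eqref{cake}, the derivative of the right-hand side at \(\tau=0\) is the right-hand side of \eqref{rel} plus
\[
\kappa\int\partial_t\Psi\,d\chi+\sum_{\text{rarefactions}}\sigma_j\Big(\kappa\int\partial_{y_j}\Psi\,d\chi-\int_{I_j}\chi_j'[a\eta]_j\,dx\Big).
\]
Outside the layers, \(a\) and \(b\) are locally constant, so \((w-b)_xp_x/p=w_x^2/w\) there. Inside the layers we use Lemmas \ref{lem:shock} and \ref{lem:rare}. The terms \(\int_{I_j}w\zeta'dx\) are absorbed by the term \(-\int_\RR w\zeta'dx\) in \eqref{rel}, and \(\int_\RR b\zeta'dx\le C\delta\). Hence the derivative is at most
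\[
-\frac\nu2\int_\RR\frac{w_x^2}w\,dx+\kappa\int\Big(\partial_t\Psi+\sum_{j=1}^N\sigma_j\partial_{y_j}\Psi\Big)d\chi+C(\kappa^2+\delta).
\]
By \eqref{Psi}, the middle term is at most \(C\kappa\delta^{2/3}\le C(\kappa^2+\delta)\). This proves \eqref{Dini}. \qed

\section{Proof of Theorem \ref{thm:inviscid}: Inviscid Limits and Stability}

\step{1} Assume first that \(\Ubar^0=U_\pm\) for \(\pm x>R\). Let \(E^\nu\coloneqq\Ecal_0^\nu+(1+R+T)\nu^{1/36}\). Then \(\limsup_{\nu\to0}E^\nu=\Ecal_0\), so \eqref{E-def} holds for small \(\nu\). For each \(t\in(0,T]\), we apply Theorem \ref{thm:main} with \(t\) as the final time. Combining \eqref{main-est} with \eqref{eta1} and with \eqref{eta2}, we obtain
\begin{equation}\label{final}
\begin{aligned}
\int_\RR\eta\big(U^\nu(t)|\Ubar(t)\big)dx&\le C\big(E^\nu+\sqrt{tE^\nu}\big),\\
\|U^\nu(t)-\Ubar(t)\|_{L^1(I)}&\le C\Big(E^\nu+\sqrt{(t+|I|)E^\nu}\Big).
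\end{aligned}
\end{equation}
These bounds are immediate at \(t=0\). Moreover, \eqref{u-h} gives
\begin{equation}\label{final-u}
\|u^\nu-h^\nu\|_{L^2(0,T;L^1(I))}=O(\sqrt\nu).
\end{equation}
Under the assumptions of (iii), \(E^\nu=O(\nu^{1/36})\), and (iii) follows from \eqref{final} and \eqref{final-u}.

\step{2} For a general \(\Ubar^0\in\Dcal_M\), let \(\Ubar^0_R\) be equal to \(\Ubar^0\) on \([-R,R]\) and to \(U_\pm\) for \(\pm x>R\). Then \(\Ubar^0_R\in\Dcal_M\), and \(o_R\coloneqq\|\Ubar^0_R-\Ubar^0\|_{L^1}\to0\) as \(R\to\infty\). By \eqref{eta1} and \eqref{Lip},
\[
\int_\RR\eta\big(U^\nu(0)|\Ubar^0_R\big)dx\le C(\Ecal_0^\nu+o_R),\qquad\sup_{t\ge0}\|S_t\Ubar^0_R-\Ubar(t)\|_{L^1}\le Co_R.
\]
We apply Step 1 to \(\Ubar^0_R\), which shows in particular that \eqref{final-u} still holds. The constant in \eqref{final} does not depend on \(R\). Using \eqref{eta1}, and letting first \(\nu\to0\) and then \(R\to\infty\), we obtain \eqref{stab} and
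\begin{equation}\label{final-L1}
\limsup_{\nu\to0}\sup_{0\le t\le T}\|U^\nu(t)-\Ubar(t)\|_{L^1(I)}\le C\Big(\Ecal_0+\sqrt{(T+|I|)\Ecal_0}\Big).
\end{equation}
If \(\Ecal_0=0\), then \eqref{final-u} and \eqref{final-L1} give (ii).

In general, \eqref{final-u} and \eqref{final-L1} show that \((v^\nu,u^\nu)\) is bounded in \(L^1_{loc}([0,\infty)\times\RR)\) as \(\nu\to0\). So it has weak limits as Radon measures along subsequences, and by \eqref{final-u} these are also the limits of \(U^\nu\). The total variation of a measure on an open set is lower semicontinuous under weak convergence. Hence \eqref{final-L1} with \(T=t_2\) gives \eqref{stab-limit}. \qed

\end{document}
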